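\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}

\title{Metrics of 2-negative curvature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every manifold of dimension $n\geq3$ carries a complete Riemannian metric for which the sum of the two largest eigenvalues of the curvature operator is negative. In particular, neither negative $k$-th intermediate Ricci curvature, $k\geq2$, nor negative isotropic curvature restricts the topology.
\end{abstract}

\maketitle

\section{Introduction}

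How much negative curvature can a manifold carry regardless of its topology? Negative sectional curvature forces a complete manifold to be aspherical. At the other extreme, Aubin \cite{aub} found metrics of negative scalar curvature on all closed manifolds of dimension $n\geq3$. Negative Ricci curvature is unobstructed too, by Gao and Yau \cite{gy} and Brooks \cite{bro} for $n=3$, and by Lohkamp \cite{loh} in general.

Between the sectional and the Ricci curvature lie the intermediate Ricci curvatures: $Ric_k<0$ means that $\sum_{i=1}^k\sec(e_0,e_i)<0$ for all orthonormal $e_0,\dots,e_k$. Lohkamp's theorem is the case $k=n-1$, and it leaves open where the obstructions begin. For the isotropic curvature of Micallef and Moore \cite{mm}, Seshadri \cite{ses} asked whether it can be made negative on every closed manifold, and proved this for orientable four-manifolds. Related results for manifolds with boundary are due to Wang and Zhu \cite{wz}.

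We consider a condition stronger than all of these, except for negative sectional curvature. A metric is {\em 2-negative} if the two largest eigenvalues of its curvature operator have negative sum. The opposite condition is very rigid: by B\"ohm and Wilking \cite{bw}, closed manifolds with 2-positive curvature operator are diffeomorphic to spherical space forms. Our result is the following.

\begin{teo}\label{main}
Every smooth manifold without boundary of dimension $n\geq3$ admits a complete smooth Riemannian metric with 2-negative curvature operator.
\end{teo}

\begin{rem}
By the Cartan--Hadamard theorem, the number $2$ cannot be lowered, either here or in the next corollary.
\end{rem}

Testing the curvature operator on $e_0\wedge e_i$ and $e_0\wedge e_j$ gives:

\begin{cor}
Every manifold of dimension $n\geq3$ admits a complete metric with $Ric_k<0$ for all $2\leq k\leq n-1$.
\end{cor}

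Testing it on $e_1\wedge e_3+e_4\wedge e_2$ and $e_1\wedge e_4+e_2\wedge e_3$ answers Seshadri's question:

\begin{cor}
Every manifold of dimension $n\geq4$ admits a complete metric of negative isotropic curvature.
\end{cor}

The proof is by induction on $n$. Handles of index less than $n$ can be attached to a convex boundary (Section \ref{s2}), but the boundary only grows in the process. The problem is to make it small again. We shrink a cube with acute corners, reversing the growth of one direction at a time (Section \ref{s5}). Its corners are closed off by tiny nonpositively curved pieces, which keep expanding (Sections \ref{s3} and \ref{s4}). The small convex boundary that comes out is fed back into the cube at an earlier time, when the cube is large. The tiny pieces are built by reflections from simply connected chambers, so the whole device embeds in $\RR^n$.

The main tool is Aubin's deformation $g\pm df^2$. In Lemma \ref{turn} we couple it with a conformal change, as in \cite{aub,cat}; the coupling used there is an infinitesimal form of Moussong's passage from Euclidean to hyperbolic cubes \cite{mou}. We also use reflection constructions \cite{dav}, slowly varying cones as in \cite{fj}, and the hyperbolic extensions of \cite{ont}.

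\section{Convex collars and handles}\label{s2}

We view $\Rm$ as a symmetric form on $\Lambda^2$ and write $S\wedge T$ for half the Kulkarni--Nomizu product. The unit sphere has $\Rm=g\wedge g$, and $\Rm<c$ means $\Rm<c\,g\wedge g$. If $S,T\geq0$, then $S\wedge T\geq0$. A metric is {\em negative} if $\Rm<0$ and {\em nonpositive} if $\Rm\leq0$. The 2-negative forms make up an open convex cone, which is stable under adding nonpositive forms. The letters $c,C$ denote positive constants.

We recall three formulas. For $dt^2+g_t$, with $A=\frac12\dot g_t$ and $B=\frac12\ddot g_t-A^2$,
\begin{equation}\label{slices}
\Rm=\Rm_{g_t}-A\wedge A-2B\wedge dt^2+(\text{mixed terms, linear in }d^\nabla A).
\end{equation}
The curvature operator of a warped product $g_0+f^2h$ is block diagonal, with blocks
\begin{equation}\label{warp}
\Rm_{g_0},\qquad-\nabla^2f/f,\qquad(\Rm_h-|df|^2)/f^2.
\end{equation}
On a nondegenerate submanifold $\{f_a=0\}$ of a pseudo-Riemannian manifold, the curvature and the Hessian of a function $u$ are the restrictions of
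\begin{equation}\label{gauss}
\Rm+\sum H^{ab}\,\nabla^2f_a\wedge\nabla^2f_b,\qquad
\nabla^2u-\sum H^{ab}\langle du,df_a\rangle\nabla^2f_b,
\end{equation}
where $(H^{ab})$ is the inverse of $H=(\langle df_a,df_b\rangle)$. Applied to a graph, \eqref{gauss} describes the metric $g+\sum E_{ab}\,df_a\,df_b$, for a constant matrix $E$, with $H=E^{-1}+(\langle df_a,df_b\rangle)$.

The first lemma is a version of Perelman's gluing \cite{per}; compare \cite{rw,wz}.

\begin{lemma}\label{glue}
Let $dt^2+g_t$ be continuous, and smooth and 2-negative for $t\leq0$ and for $t\geq0$. Suppose that $0<A_-<A_+$ and $\Rm_{g_0}<A_-\wedge A_-$ at $t=0$. Then $g_t$ can be smoothed near $t=0$ so that the metric is 2-negative, with $A>0$ and $\Rm_{g_t}<A\wedge A$ there. The result is negative if both sides are. The smoothing is linear in $g_t$ and acts only in the variable $t$.
\end{lemma}

\begin{proof}
On $[-\delta,\delta]$ replace $g_t$ by the cubic with the same $1$-jets at $\pm\delta$. Then $A$ is within $O(\delta)$ of the segment $[A_-,A_+]$, $d^\nabla A$ is bounded, and $B=(A_+-A_-)/2\delta+O(1)$. So this piece is negative for small $\delta$. The family is now $C^1$. Mollifying it at $\pm\delta$ gives curvatures arbitrarily close to convex combinations of the one-sided ones.
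\end{proof}

We write $h_0\prec h_1$ if there is a 2-negative collar $dt^2+g_t$, with $A>0$ and $\Rm_{g_t}<A\wedge A$, such that for some $r_0,r_1>0$
\[
\text{the first slice is }r_0^2h_0\text{ with }A>1/r_0,\qquad
\text{the last slice is }r_1^2h_1\text{ with }A<1/r_1.
\]
By scaling and Lemma \ref{glue}, this relation is transitive.

\begin{lemma}\label{mono}
If $h_s$, $s\in[0,1]$, satisfies $\partial_sh_s>0$ and $\Rm_{h_s}<1$, then $h_0\prec h_1$. The collar can be taken negative, with $r_1/r_0$ arbitrarily large.
\end{lemma}

\begin{proof}
For small $\delta$ the path $k_s=(1-\delta s)h_s$ has the same properties. Take $g_t=t^2k_{\eps\log t}$. In orthonormal frames $tA=1+\frac\eps2\partial_sk$ and $t^2B=\frac\eps2\partial_sk+O(\eps^2)$, while $t^2d^\nabla A=O(\eps)$. The claim follows from \eqref{slices} for small $\eps$.
\end{proof}

We call such paths {\em increasing}. With one positive eigenvalue allowed, a collar of Kasner type can instead shorten one direction, at a small cost in the others.

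\begin{lemma}\label{kasner}
Let $\Rm_h<1$, $0<p<1<L$ and $0\leq\zeta\leq1$. Let $\theta$ be a unit $1$-form near $\operatorname{supp}\zeta$. If locally $\theta=ds$ is parallel and $\zeta=\zeta(s)$, then
\[
h\prec\kappa^2\big(h-\theta^2+(1-\zeta+\zeta/L)^2\theta^2\big),\qquad\kappa=4L^p/p.
\]
The condition on $\theta,\zeta$ is not needed on a region where $(h,\theta,\zeta)$ is a fixed compact configuration, scaled up by a sufficiently large factor.
\end{lemma}

\begin{proof}
For $1\leq t\leq L$ take $g_t=(2/p)^2\big(b^2(h-\theta^2)+a^2\theta^2\big)$, where $b=t^{1+p}$ and $a=(1-\zeta)b+\zeta t^p$. Then $p\leq tA\leq1+p$. Under the condition on $\theta,\zeta$ we have $d^\nabla A=0$ and $\Rm_{g_t}<p^2/4t^2$. One eigenvalue of \eqref{slices} is $-\ddot a/a\leq p(1-p)/t^2$, and all the others are at most $-p(1+p)/t^2$. In the scaled case, $\Rm_{g_t}$ and $d^\nabla A$ tend to zero with the inverse of the factor.
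\end{proof}

A metric $\rho^{-2}\bar g$ is {\em conformally compact} if $\bar g$ is smooth up to $\Sigma=\{\rho=0\}$ and $|d\rho|_{\bar g}=1$ there.

\begin{lemma}\label{infty}
Let $h$ be any metric on $\Sigma$. A conformally compact metric can be changed in an arbitrarily small neighbourhood of $\Sigma$, on which it stays negative, so as to equal $\rho^{-2}(d\rho^2+h)$ near $\Sigma$.
\end{lemma}

\begin{proof}
Use a collar orthogonal to $\Sigma$, and interpolate linearly between $\bar g$ and $d\rho^2+h$ with a cut-off function of $\log\rho/\log\delta$. The curvature is $-|d\rho|^2+O(\rho|\partial\bar g|+\rho^2|\partial^2\bar g|)$, which tends to $-1$ as $\delta\to0$.
\end{proof}

We shall prove the following statement by induction on $n\geq3$.

\smallskip
$(T_n)$\quad {\em For every $R$, every closed connected $n$-manifold has a 2-negative metric containing a ball of radius $R$ of $\HH^n$.}

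\begin{lemma}\label{handle}
Assume $(T_k)$ for $3\leq k<n$. Attach a handle of index $k<n$ to the boundary at infinity of a conformally compact 2-negative $n$-manifold. The result carries a metric of the same kind, unchanged on a given compact set.
\end{lemma}

\begin{proof}
For $k=0$ add a copy of $\HH^n$. Otherwise, by Lemma \ref{infty}, near the attaching sphere the metric is
\[
\rho^{-2}(d\rho^2+|dx|^2+g_{\Sp^{k-1}})=g_{\HH^{n-k}}+\cosh^2\!d\;r^{-2}(dr^2+g_{\Sp^{k-1}}).
\]
Here $r^2=\rho^2+|x|^2$ and $d$ is the distance from a point of $\HH^{n-k}$.

We replace the part $r<r_0$ of the second factor, $r_0<1$, by a disc $D^k$ which has $\Rm<1$ and is 2-negative if $k\geq3$. Its boundary collar must be $dt^2+f^2g_{\Sp^{k-1}}$ with $f=e^t/r_0$ increasing inwards. For $k\leq2$ this is elementary. For $k\geq3$, take a metric on $\Sp^k$ given by $(T_k)$ with $\cosh R>2/r_0$, and scale it up by a large factor. Inside the hyperbolic ball, continue the warping function towards the centre as a strictly convex function until it equals $e^t/r_0$, and discard the rest of the ball. This part is negative since $f'>1$.

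By \eqref{warp}, the new metric has eigenvalues $-1$ and $-1+(1+\mu_i)/\cosh^2d$, where $\mu_i$ are those of $D^k$. So it is 2-negative. It is conformal to the product of a hemisphere with $D^k$, which is the handle.
\end{proof}

These two lemmas also apply if $\Sigma$ has a Euclidean end, over which the metric is hyperbolic. They change nothing over that end.

\section{Aubin's deformation: folds and caps}\label{s3}

A {\em chamber} is a compact Riemannian manifold with corners of the following kind. Its facets, called {\em mirrors}, are coloured so that mirrors of one colour are disjoint. Its metric is smooth on the closed manifold obtained by doubling successively along all colours. Lemmas \ref{glue}--\ref{infty} respect these reflections. A simply connected nonpositive chamber is convex in the universal cover of its double. So it embeds in Euclidean space of the same dimension, and its squared distance functions are smooth with Hessian at least $2$.

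\begin{lemma}\label{collar}
Let $(Y,h)$ be a simply connected nonpositive chamber. There are $C,C_1$ such that, for every $\eta>0$, the following hold.
\begin{itemize}
\item[(i)] $Y$ has a metric $h_1$ with $\Rm\leq\eta$ in which every mirror has a product collar $\{0\leq y\leq1\}$. We write $Y_w$ for $(Y,h_1)$ with these collars given length $w$.
\item[(ii)] There is a function $\psi$ on $Y_1$ with $\nabla^2\psi\geq\frac32h_1$ and $|d\psi|\leq C$, such that $\psi-(y^2-C_1y)$ is independent of $y$ on each collar.
\item[(iii)] If $\sqrt\eta<\lambda<R$, there are increasing paths from $R^2h$ to $\lambda^2Y_w$, for some $w\leq CR^2/\lambda^2$, and from $\lambda^2Y_1$ to $C^2\lambda^2h$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $\psi=2d(\cdot,o)^2$ and treat the mirrors one at a time. Write the metric as $dy^2+k_y$ in Fermi coordinates, and let $A=\frac12\partial_yk_y$. Let $\rho$ be convex, with $\rho=0$ near $0$, $\rho=y-\delta$ for $y\geq2\delta$, and $\rho''\leq C/\delta$. Put $\pi(y,p)=(\rho(y),p)$. The metric $dy^2+k_{\rho(y)}$ has curvature
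\[
\pi^*\Rm+(1-\rho'^2)A\wedge A-2\rho''A\wedge dy^2.
\]
If $-C\leq\Rm\leq\eta'$, then $-2\eta'\rho\leq A\leq C\rho$ where $\rho'<1$. So the new curvature is bounded, and it is at most $C\eta'+O(\delta)$. The same holds along the path $(1-s)y+s\rho$, and while we lengthen the resulting product collar. Product collars of other mirrors are preserved.

By Cheeger's lemma, the injectivity radius of the double is bounded below independently of $\eta'$ and $\delta$, and hence so is the width of the Fermi collar. Absorbing the added length in that collar, we get a path of metrics on $Y$ with bounded speed.

The Hessian of $\psi\circ\pi$ is $\pi^*\nabla^2\psi+\rho''\partial_y\psi\,dy^2+O(\delta)$. Add a decreasing convex function of $y$, with bounded slope, which vanishes for $y\geq3\delta$ and has second derivative at least $2+C\rho''$ where $\rho'<1$. This costs only $O(\delta)$ in the other directions. The slopes can be made equal at the end, inside the product collars. This proves (i) and (ii), and gives a path $h_s$ from $h$ to $h_1$ with $\Rm\leq\eta$ and $|\partial_sh_s|\leq C$.

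Multiplied by $e^{2Cs}$, this path and its reverse have positive derivative. Finally extend $\psi$ to longer collars by the formula in (ii), and let $\Phi_s$ be its gradient flow. It maps $Y_1$ onto $Y_w$ with $w\leq Ce^{2s}$, and $e^{-2s}\Phi_s^*h_1$ has positive derivative. This proves (iii).
\end{proof}

Consider a domain $\{u_a\geq0\}$. Take convex curves $\Gamma_a$ in the $(u,s)$-plane which lie in $\{s=0\}$ for $u\geq\delta$ and end vertically on $\{u=0\}$, extending smoothly by reflection in $s$. The {\em fold} of the domain is the submanifold $\{(u_a,s_a)\in\Gamma_a\}$ of its product with Euclidean space. Off the vertical parts its metric is $g+\sum dF_a(u_a)^2$, and the ends of the curves are mirrors. Let $\sigma_a$, $\vartheta_a$ and $k_a$ be the arc length, the inclination and the curvature of $\Gamma_a$.

\begin{lemma}\label{fold}
Suppose that at each point the forms $du_a$ with $u_a\leq\delta$ are parallel and independent, and that the inverse $G$ of their Gram matrix has $G_{ab}\leq0$ for $a\neq b$. Then the curvature of the fold is at most
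\[
\Rm+c\sum_{a\neq b}G_{ab}\,k_ak_b\sin\vartheta_a\sin\vartheta_b\;d\sigma_a^2\wedge d\sigma_b^2.
\]
\end{lemma}

\begin{proof}
With $T=\operatorname{diag}(\tan\vartheta_a)$, in \eqref{gauss} we have $H^{-1}=I-T(G+T^2)^{-1}T$. The Hessians are $k_a\,d\sigma_a^2/\cos\vartheta_a$, up to a common sign. The Neumann series of $(G+T^2)^{-1}$ about its diagonal has nonnegative terms, so its $ab$-entry is at least $-c\,G_{ab}\cos^2\vartheta_a\cos^2\vartheta_b$. The vertical parts follow by continuity in the $\vartheta_a$.
\end{proof}

The next lemma closes an arbitrarily large convex end by mirrors.

\begin{lemma}\label{cap}
Let $(Y,h)$ be a simply connected nonpositive chamber and $R>0$. There is a compact nonpositive manifold $Z$, whose boundary consists of mirrors and a copy of $Y$, with these properties. Near $Y$ it is negative. The induced metric on $Y$ is $R^2h$, with $A>1$ for the inward normal. Removing the mirrors disjoint from $Y$ leaves $Y\times[0,1)$, and these mirrors have product collars.
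\end{lemma}

\begin{proof}
Fix a small $\lambda$ and $\eta<\lambda^2/4$. By Lemmas \ref{glue}, \ref{mono} and \ref{collar}, it suffices to construct $Z$ with boundary $\lambda^2Y_w$ for some arbitrarily large $w$.

{\em The cells.} Put $\eps=\lambda C_1$. Cut $\lambda^2Y_w$, for suitable $w$, along the hypersurfaces which extend the mirrors of $Y_1$, and along their outer parallels at distances $\eps,2\eps,\dots$. Each cell is a face of $\lambda^2Y_1$ times a cube $[0,\eps]^j$. Call its metric $k$ and put $\phi=\lambda^2\psi+\sum(y_i^2-\eps y_i)$. Then $\nabla^2\phi>k$ and $|d\phi|\leq C\lambda$.

Near each facet $\{y_a=0\}$ of a cell, $\phi$ is the sum of $\varphi(y_a)=y_a^2-\eps y_a$ and a function on the facet. These data are the same on both sides of a cut. Extend each cell by product collars $\{y_a\leq0\}$. Extend $\varphi$ convexly, with $\varphi''>0$ near $0$ and $\varphi$ linear for $y_a\leq-\eps$.

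{\em The metric.} Let $\chi(x)$ be convex, with $\chi'(0)=1$, $\chi''(0)>0$, and $\chi'=2$ for $x\geq1$. On the extended cell times $[0,\infty)$ set
\[
g=dx^2+k-2\,d\chi\,d\phi,\qquad N^2=1-\chi'^2|d\phi|^2,\qquad X=\partial_x+\chi'\nabla\phi.
\]
Then $g^{-1}=N^{-2}X\otimes X+k^{-1}$, and \eqref{gauss} gives
\[
\Rm_g=\Rm_k-N^{-2}\big(\chi'^2\nabla^2\phi+2\chi''dx^2\big)\wedge\nabla^2\phi\leq0,\qquad\nabla^2_gx\geq0.
\]
Near $x=0$, over the original cell, $g$ is negative.

Let $u_a(x,y_a)$ be constant along $X$, vanish at $x=y_a=0$, and equal $y_a+\eps_1x+\text{const}$ where $x\geq1$ and $y_a\leq-\eps$. Here $\eps_1=2|\varphi'(-\eps)|$. In that region $du_a$ is parallel and of unit length. Everywhere the forms $du_a$ and $dx$ are mutually orthogonal. Since $Xu_a=0$, the coefficient of $\nabla^2\phi$ in $\nabla_g^2u_a$ vanishes. Hence $\nabla_g^2u_a$ involves only $dx$ and $du_a$, and its $dx^2$-coefficient is
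\[
\alpha=N\langle du_a,dN\rangle=-\chi'^2\varphi'\varphi''\,\partial_{y_a}u_a\geq0.
\]
Choose $x_1>0$ such that $\alpha\geq c$ near $\{u_a=0,\ x\leq x_1\}$.

{\em The sides.} Let $\kappa(x)$ be nondecreasing and constant for $x\geq x_1$, with $\kappa(0)=1$, $\kappa'(0)=2$ and $\kappa''(0)>0$. Fold $\{u_a\geq0\}$ inside the warped product $g+\kappa^2\sum ds_a^2$. Use an increasing concave profile $F$ with $|F''|\geq KF'(1+F'^2)$. This says $k_a\geq K\sin\vartheta_a$, and any $K$ is reached by scaling down one such curve.

The conormals of the constraints $F(u_a)-s_a$ are mutually orthogonal. Their Hessians have the form
\[
F'\alpha\,dx^2+2\beta\,dx\,du_a+(F''+O(F'))\,du_a^2.
\]
So each contributes at most $-cK\alpha F'^2dx^2\wedge du_a^2$ to \eqref{gauss}. The only ambient term that can be positive is $-2\kappa\kappa''F'^2dx^2\wedge du_a^2$, and it is supported in $x\leq x_1$. For large $K$ the fold is therefore nonpositive, and it is negative near $x=0$. At $x=0$,
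\[
A=N^{-1}\Big(\nabla^2\phi+2\sum ds_a^2\Big)>k+\sum ds_a^2.
\]

{\em The top.} For large $L$ put $\ell=L-x+2\phi$. For $x\geq1$ we have $g=d\ell^2+k-4\,d\phi^2$, so $d\ell$ is parallel and of unit length. Moreover $\langle d\ell,du_a\rangle=-\eps_1$ where $u_a$ is affine. For each set $S$ of indices with $y_a<0$, including $S=\emptyset$, impose
\[
\ell_S:=\ell+\eps_1\sum_{a\in S}u_a-|S|^2\geq0.
\]
All $\ell_S$ decrease along $X$ at a definite rate for $x\geq1$, so each flow line is cut once.

Call $S$ active where $\ell_S\leq1/4$. If $S$ is active and $a\in S$, comparison with $S\setminus\{a\}$ bounds $u_a$. So for large $L$ we are in the region where $u_a$ is affine. Comparison with $S\cup\{a\}$ shows that $S$ contains every $a$ for which $u_a$ is small. Thus $d\ell_S\perp du_a$ for these $a$. The identity
\[
\ell_S+\ell_{S'}=\ell_{S\cup S'}+\ell_{S\cap S'}+2\,|S\setminus S'|\,|S'\setminus S|
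\]
shows that the active sets form a chain. Their Gram matrix is $1-\eps_1^2\max(|S|,|S'|)$. It is positive definite, and its inverse is tridiagonal with negative entries next to the diagonal. By Lemma \ref{fold} we can fold along all $\ell_S$ too, with curves ending in vertical segments, and keep $\Rm\leq0$. We colour the new mirrors by $|S|$.

The pieces over adjacent cells are mirror images near their common side, so they glue smoothly. At $x=0$ the folds only lengthen the product collars. This gives $Z$.
\end{proof}

\section{Resolution of acute corners}\label{s4}

From now on $m=n-1$. Let $P$ be a manifold with corners of dimension at most $m$, inside a Riemannian manifold $N$ of the same dimension. Suppose that along the intersection of the facets in a set $J$ we have
\[
N=N_J\times\RR^J,\qquad P=\{\langle y_J,e_i\rangle\leq0,\ i\in J\}.
\]
Here the $e_i$ form a basis of unit vectors of $\RR^J$ with $\langle e_i,e_j\rangle=-\gamma$, where $1/m\leq\gamma\leq1/|J|$. For $J\subset J'$, the coordinate $y_J$ is the orthogonal projection of $y_{J'}$. Our examples are Euclidean polyhedra and the cubes of Section \ref{s5}.

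Write $y_J=\sum a_i^Je_i$, and call $J$ {\em admissible} where all $a_i^J\geq0$. Let $\lambda>0$ be a function on $N$, possibly depending on a time $t$. Let $\lambda_J$ be the pull-back of $\lambda|_{N_J}$. Define
\begin{equation}\label{z}
z^2=\int\max_{J\text{ admissible}}\big(c_J\lambda_J^2+|y_J|^2\big)\,dc,
\end{equation}
where the $c_J$ are averaged independently over $[4^{-|J|},2\cdot4^{-|J|}]$ with fixed smooth densities. The same formula for the face $P\cap N_J$, with the sets $J'\supset J$, defines a function $z_J$ on $N_J$. Put
\[
U_J=\{a_i^J>R_0z_J\text{ for all }i\in J\}.
\]

\begin{lemma}\label{deep}
There is $R_0$ such that for every $R$, if $|d\lambda|$ is small enough, the following hold within distance $R\lambda$ of $P$. The function $z$ is smooth, and $z^2=z_J^2+|y_J|^2$ on $U_J$. If $U_I$ meets $U_J$, then one of $I,J$ contains the other. If $I\subset J$, then $U_I\cap U_J$ is a union of fibres of $U_I\to N_I$.
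\end{lemma}

\begin{proof}
An admissible set with a vanishing coefficient is beaten in \eqref{z} by a smaller set. So \eqref{z} is locally a regularized maximum of smooth functions.

Consider a point of $U_J$. If $J'\supset J$ is admissible for the face, then $|y_{J'}-y_J|\leq z_J$, and so $J'$ is admissible for $P$. Let $y=\sum a_ie_i$ be the displacement from the nearest point of $P$. It follows that $y$ is one of these $y_{J'}$, and that
\[
a_i\geq(R_0-C)z_J\quad(i\in J),\qquad a_i\leq Cz_J\quad(i\notin J).
\]
Thus $J$ consists of the largest coefficients, which gives the nesting. Every admissible $I$ satisfies $|y_I|^2\leq|y|^2-|y-y_I|^2$, since $y$ is the projection onto the cone spanned by the $e_i$. If $I\not\supset J$, then $|y-y_I|\geq cR_0\lambda$, so $I$ does not attain the maximum. This gives the formula for $z$.

Finally let $I\subset J$, and suppose that $a_i^J>R_0z_J$ for $i\in J\setminus I$ at a point of $U_I$. This is a condition on the base point. For $i\in I$ it implies $a_i^J\geq(R_0-C)z_I\geq c(R_0-C)R_0z_J>R_0z_J$.
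\end{proof}

On $U_J$ use the coordinate $\xi=y_J/z_J$. It ranges in the subset $D_j=\{a_i>R_0\}$, $j=|J|$, of the hyperboloid model of $\HH^j$, and
\begin{equation}\label{hyp}
|dy_J|^2-dz^2=-dz_J^2+z_J^2\,g_{\HH^j}.
\end{equation}
We modify these fibres for $j=1,2,\dots$ in turn. By Lemma \ref{deep}, the steps before $j$ turn $D_j$ into a manifold $W_j$ that does not depend on the base point, on $P$ or on $\lambda$. Step $j$ replaces the end of $W_j$ by a compact piece with mirrors, giving a manifold $X_j$. It is performed on the disjoint sets $U_J$ with $|J|=j$. The final result, with metric $g_N-dz^2$ on the unmodified part, is the {\em resolution} $P^\#$.

\begin{lemma}\label{pieces}
The manifolds $X_j$ can be chosen nonpositive and depending smoothly on $\gamma\in[1/m,1/j]$. Only points within distance $R\lambda$ of $P$ are used in $P^\#$, for a fixed $R$. If $P$ is compact and simply connected, $N$ is nonpositive and $\lambda$ is constant, then $P^\#$ is a simply connected nonpositive chamber.
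\end{lemma}

\begin{proof}
For $X_1$ cut the half-line $D_1$ at a point, which becomes a mirror. Suppose that $X_j$ is defined for $j<k$.

If among $\lambda$ and the coefficients $a_i\geq\lambda$ two consecutive values have a huge ratio, then the point lies far out in some $U_J$, and it is removed by step $|J|$ at the latest. The same applies to the base points of the pieces already inserted. This gives the bound $R$.

For constant $\lambda$ the functions $z_J$ are convex with $|dz_J|<1$. By \eqref{gauss}, $g_{N_J}-dz_J^2$ is nonpositive and $z_J$ is convex for it. So \eqref{warp} shows that the resolution is nonpositive. Each step replaces a product end by a product, which keeps the homotopy type. Different steps use different colours. This proves the last claim when $P$ has no faces of codimension $\geq k$.

By the same gap argument, the coefficients have bounded ratios on the unmodified part of $W_k$, and on the bases of its modified parts. The latter have the form $g_{\HH^{k-j}}+\cosh^2\!d\;g_{X_j}$, which is conformal to the product of a hemisphere with $X_j$. Hence $W_k$ has compact frontier and a conformally compact end. Its boundary at infinity is a chamber $Y$.

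We claim that $Y$ is diffeomorphic to $\Delta^\#$, where $\Delta\subset\RR^{k-1}$ is the regular simplex. Let $e_i^0$ be the unit normals of $\Delta$, and put
\[
e_i=(\sqrt{1-\sigma^2}\,e_i^0,\sigma),\qquad P_\sigma=\{\langle x,e_i\rangle\leq1\}\subset\RR^k.
\]
For $\sigma>0$ this is a cone, and $P_0=\Delta\times\RR$. Perform the steps $j<k$ on $P_\sigma$ with $\lambda=1$. On $U_J$ the last coordinate of $\RR^k$ is
\[
\ell=\ell|_{N_J}+\sigma z_J\,l_j(\xi),
\]
where $l_j>0$ is the sum of the coefficients. Extending $l_j$ inductively to a positive function on $X_j$, even at the mirrors, extends $\ell$.

This extension is proper, and it is a submersion on every stratum. Indeed, take a vector $v\neq0$ such that $-v$ is a recession direction of the face $P_\sigma\cap N_J$ and $d\ell(v)>0$. The convex function $z_J$ is bounded in the direction $-v$, so $dz_J(v)\geq0$. Therefore $\ell$ increases along $v$ when $\xi$ is fixed.

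For $\sigma>0$ the function $1/\ell$ is a defining function of $Y$. So $Y$ is diffeomorphic to every level set of $\ell$. The level sets $\{\ell=0\}$ do not involve the vertex, and they form a smooth compact family down to $\sigma=0$. This proves the claim.

Thus $Y$ is simply connected and has a nonpositive metric $h$. By Lemma \ref{infty} we make the end of $W_k$ equal to $\rho^{-2}(d\rho^2+h)$. We cut it and attach a scaled copy of a manifold $Z$ from Lemma \ref{cap}, using Lemma \ref{glue}. One $Z$ serves for all $\gamma$. This defines $X_k$.
\end{proof}

\section{A shrinking cube}\label{s5}

Fix $\gamma=1/m$ and consider
\[
\mathcal K=\Big\{x=\sum x^ie_i\in\RR^m:\ x^i\geq0,\ \langle x,e_i\rangle\leq1\Big\}.
\]
It is combinatorially a cube. Let $x_*$ be the vertex opposite to $0$. The Gram matrix of the $dx^i$ is inverse to $(\langle e_i,e_j\rangle)$. Fold $\mathcal K$ along the facets $x^i=0$, with $\delta<1/2$. Use curves that have $k_i>0$ on one interval and end with a vertical segment. Then reflect in the $m$ resulting mirrors.

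By Lemma \ref{fold} we get a nonpositive cube $Q$. The vertical segments form $m$ product {\em slabs} with coordinates $s_i$, which intersect in a flat box. On the facet $\langle x,e_i\rangle=1$ we have $x^i\geq1$. So $Q$ is as in Section \ref{s4}, with $y_J$ the projection of $x-x_*$.

A {\em cube metric} of scale $b$ is obtained by multiplying lengths by $b$ and then changing the length elements in the interior of the slabs to $a_i(s_i)\,ds_i$, with $a_i$ even. We consider metrics on $Q\times I$ of the form
\begin{equation}\label{form}
g=e^{2u_1}dt^2+e^{2u_2}h_t+du_3^2.
\end{equation}
Here $h_t$ is a cube metric of scale $b(t)$, and near each face $u_i-c_i(t)|y_J|^2$ is independent of $y_J$. All data are defined slightly beyond $\partial Q$.

\begin{lemma}\label{turn}
There are cube metrics $h_-,h_+$ such that, for every small $\sigma>0$, some metric \eqref{form} has the following properties.
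\begin{itemize}
\item[(i)] It begins as $dt^2+e^{2t}h_-$, $t\geq0$. It ends with a copy of $\sigma^2(dt^2+e^{2t}h_+)$, $-1\leq t\leq0$.
\item[(ii)] Up to some time it is 2-negative. From then on it is nonpositive and all $u_i=0$.
\item[(iii)] There is a function $\tau$ with $\partial_t\tau>0$ and $\nabla^2\tau>0$ on $\ker d\tau$. Near the beginning, and on the final piece in (i), it depends only on $t$.
\end{itemize}
\end{lemma}

\begin{proof}
{\em The slices.} Take $a_i=(1-\zeta(s_i))b+\zeta(s_i)b_i$, where $\zeta$ is a cut-off equal to $1$ around the middle of the slab. For the family $h_t$ we have $d^\nabla A=0$, and $B$ has eigenvalues $\ddot b/b$ and $\ddot a_i/a_i$.

Start with $\dot b/b=\dot b_i/b_i=1$. For one $i$ at a time, lower $\dot b_i/b_i$ to $-1$ at a rate of at most $1/2$. Meanwhile $B$ has at most one eigenvalue below $1$, and that one is at least $-1/2$. Next lower $\dot b/b$ to a small $\delta>0$, keeping $\ddot b>0$. Choose the initial values so that $b_i=b=1$ at the time $t_0$ when this is done. On $[t_0+1,t_0+2]$ lower $\dot b/b$ to $-\delta$, with $\ddot b/b\geq-C\delta$. After $t_0+3$ raise all $\dot b_i/b_i$ to $-\delta$.

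The concavity of $b$ is compensated as follows. On the folded $\mathcal K$ take the squared distance from $x_*$. Reparametrize it in each $s_i$, inside $\{\zeta=1\}$, so that it is independent of $s_i$ near the middle of the slab. The slices $\{s_i=\text{const}\}$ are totally geodesic. So, for $t\in[t_0,t_0+3]$, the Hessian is at least $h_t-C\sum ds_i^2$, summed over those $i$ with $\zeta(s_i)=1$. The constant does not depend on $\delta$. Multiply this function by $\sqrt\delta$ and by a cut-off in $t$ supported in that interval and equal to $1$ on $[t_0+1,t_0+2]$. Call the result $\nu$. For small $\delta$, any two eigenvalues of $B+\nabla^2\nu$ have positive sum at all times.

{\em The tangential curvature.} For each $h_t$, in arc length coordinates $b\,s_i$ on the slabs, put
\[
q=b^2\Big(|x-x_*|^2+\sum q_i(s_i)\Big).
\]
Here $q_i=s_i^2$ near the start $s_i=0$ of the fold. From just before the vertical segment on, $q_i=(s_i-w_i)^2$, where $w_i$ is the middle of the slab. By \eqref{gauss},
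\[
D:=\nabla^2q-2h_t=\sum\rho_i\,d\sigma_i^2,\qquad|\rho_i|\leq Ck_i\sin\vartheta_i.
\]
Indeed, $q_i''-2$ is supported where $k_i\sin\vartheta_i\geq c$, and the other terms carry the factor $k_i$. Near $s_i=0$, the $i$-th unit conormal has inner product $O(\sin\vartheta_i)$ with $dq$ and with the other conormals. Lemma \ref{fold} now gives $D\wedge D\leq-C\,\Rm_{h_t}$.

For a function $k(t)$ and a small $\eps$, set
\[
g=e^{2\eps\nu}dt^2+\eps\,e^{2\eps k^2q}h_t+\tfrac12\eps^2\,d(kq)^2.
\]
This has the form \eqref{form}. Put $r=t/\sqrt\eps$. The conformal factor and the last term contribute
\[
-2\nabla^2q\wedge h_t+\tfrac12\nabla^2q\wedge\nabla^2q=\tfrac12D\wedge D-2h_t\wedge h_t,
\]
times $\eps k^2$, to the curvature of $g/\eps$. Hence
\[
\Rm_{g/\eps}\leq\tfrac12\Rm_{h_t}-\eps\Big[2k^2h_t\wedge h_t+A\wedge A+2(B+\nabla^2\nu)\wedge dr^2\Big]+O(\eps^{3/2}).
\]
Near the two ends $A$ is a nonzero multiple of $h_t$ and $B>0$. There we let $k$ fall to zero, and elsewhere we take $k$ large. Then $g$ is 2-negative for small $\eps$.

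{\em The contraction.} We have reached $dt^2+\eps b^2h$, with $h$ fixed and $\dot b<0$. Continue $b$ as a positive convex function with $|\dot b|\leq1$, ending with $b=\sigma e^{(t-t_+)/\sigma}$ on $[t_+-2\sigma,t_+]$. This part is nonpositive, and (i) and (ii) hold with $h_+=\eps h$.

For (iii), let $ds=dt/b$ and let $\psi$ be the squared distance from the centre of $Q$ in the metric $b^{-2}h_t$. Put $\tau=s+\eps K\psi$. Before the contraction, its Hessian on $\ker d\tau$ is $\eps(A/b+K\nabla^2\psi)+O(\eps^2)$. During the contraction $g=b^2(ds^2+\eps h)$, and this Hessian is $\eps K\nabla^2\psi+\dot b\,(ds^2+\eps h)$, with $ds=O(\eps)$. Both are positive for large $K$ and small $\eps$, independently of $\sigma$. Finally cut off $K$ near the beginning and on $[t_+-2\sigma,t_+-\sigma]$, where $\dot b\geq c$ and the slices are umbilic.
\end{proof}

We now resolve the corners of a metric \eqref{form}. Given $\lambda$ on $Q\times I$, define $z$ by \eqref{z}. Let $\tilde g$ be obtained from $g$ by replacing $u_i$ with $\tilde u_i=u_i-c_i(t)z^2$. Put
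\[
g^\#=\tilde g-e^{2v}dz^2,\qquad e^v=b\,e^{\tilde u_2}.
\]
On $U_J$ the $\tilde u_i$ do not depend on $y_J$. By \eqref{hyp}, $g^\#$ is there a warped product with fibre $D_j$ and warping function $f=e^vz_J$. So the fibres can be replaced by $X_j$ as before, and we get a metric $g^\#$ on $Q^\#\times I$.

\begin{lemma}\label{resolve}
Let $g$ be a metric \eqref{form} with property {\rm(ii)} of Lemma \ref{turn}. Suppose that
\begin{equation}\label{steep}
\nabla^2\lambda\geq\frac{d\lambda^2}{2\lambda}+\Lambda\lambda g,\qquad\partial_t\lambda\geq\Lambda\lambda,\qquad\lambda+|d\lambda|\leq\Lambda^{-1}.
\end{equation}
If $\Lambda$ is large, then $g^\#$ is a 2-negative Riemannian metric. The size of $\Lambda$ needed near a slice depends only on $g$ near that slice.
\end{lemma}

\begin{proof}
First consider $\tilde g-e^{2v}dz^2$ within distance $R\lambda$ of $Q\times I$. The constants depend on $R$ but not on $\Lambda$. For large $\Lambda$ we have $e^v|dz|\leq1-c$, so this metric is Riemannian.

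Let $u^2=c_J\lambda_J^2+|y_J|^2$. Since $g$ is invariant under $y_J\mapsto-y_J$, the submanifold $N_J\times I$ is totally geodesic. So the Hessians of $y_J$ and $\lambda_J$ differ from $0$ and from the pull-back of $\nabla^2\lambda$ by terms $O(|y_J|)g+dy_J\cdot O(1)$. The Hessian of the Euclidean norm of $(\sqrt{c_J}\lambda_J,y_J)$ is of size $1/\lambda$ across the radial direction, and the term $d\lambda^2/2\lambda$ controls that direction. Together they give $c(d\lambda_J^2+|dy_J|^2)/\lambda$, which absorbs the errors with the help of $\Lambda\lambda g$. Thus
\[
\tfrac12\nabla^2(u^2)\geq(1+c)\,du^2+c\Lambda u^2g.
\]
This inequality passes to maxima and, by Cauchy--Schwarz, to averages of $u^2$. Therefore
\begin{equation}\label{hess}
\nabla^2z\geq c\,(dz^2/z+\Lambda zg).
\end{equation}

In particular $\nabla^2(c_iz^2)$ lies between $\pm Cz\nabla^2z$. Our metric is induced on the graph $s=z$ in $\tilde g-e^{2v}ds^2$. On this graph the Hessian of $z-s$ is
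\[
\nabla^2z+2\,dv\,dz-e^{2v}\langle dv,dz\rangle dz^2\geq\tfrac12\nabla^2z.
\]
The ambient curvature is $\Rm_{\tilde g}+2e^v\nabla^2e^v\wedge ds^2$. On the graph it exceeds $\Rm_g$ by at most $C(zg+z^2\nabla^2z)\wedge\nabla^2z+O(z)$, and the term $O(z)$ is absent where the $u_i$ vanish. By \eqref{gauss} and \eqref{hess},
\[
\Rm_{g^\#}\leq\Rm_g+O(z)-c\,\nabla^2z\wedge\nabla^2z.
\]
So the nonpositive part of $g$ becomes negative.

On the 2-negative part use $\nabla^2z\wedge\nabla^2z\geq c\Lambda\,dz^2\wedge g$. Where $|dz|$ is below a small fixed threshold, $g^\#$ is close to $g$ and 2-negativity persists. Elsewhere, as $\Lambda\to\infty$, the eigenvalues of $\Rm_g-c\Lambda\,dz^2\wedge g$ with respect to $g^\#$ tend either to $-\infty$ or to those of $\Rm_g$ on $\Lambda^2\ker dz$. So $g^\#$ is 2-negative, with eigenvalues at most $C$.

At a modified point, take the largest $J$ whose inserted piece contains it. The first two blocks of \eqref{warp} are the same as for the hyperbolic fibre over the same base point, which we have just treated. The third block is at most $-|d\log f|^2\leq-c\Lambda^2$, because $X_j$ is nonpositive and $\partial_tz_J\geq c\Lambda z_J$.
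\end{proof}

\section{Proof of Theorem \ref{main}}

Let $n\geq3$ and assume $(T_k)$ for $3\leq k<n$. Let $M$ be a closed connected $n$-manifold. We prove $(T_n)$ in Steps 1--5, and treat open manifolds in Step 6.

\subsection*{Step 1}
We decompose $M$. Fix one mirror $G$ of $X_m$ created in the last step of its construction. It has a product collar. Give its copies in $Q^\#$, one at each vertex, a colour of their own. Doubling $Q^\#$ along all the other colours gives a connected manifold $F$ with boundary. Let $DF=F'\cup F''$ be the double of $F$.

The manifold $DF$ embeds in $\RR^n$. Indeed, $Q^\#$ embeds in $\RR^m$. If $S$ is a two-sided hypersurface with corners and $u$ defines its mirrors of one colour, then the double of $S$ along that colour is the two-sided hypersurface $\{s^2=\delta u\}$ in a tubular neighbourhood $S\times(-1,1)$.

Choose balls $B'\subset F'$ and $B''\subset F''$, each in the flat box of one cube. Let $\Omega$ be $DF\times[0,1]$ with an orientable $1$-handle attached to the bottom at $B'$ and $B''$. It embeds in $\RR^n$, hence in $M$. So
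\[
M=H\cup\Omega\cup V,\qquad\partial H=\widehat F,\quad\partial V=DF,
\]
where $\widehat F$ is $DF\setminus(B'\cup B'')$ with the two boundary spheres joined by a neck.

View $V$ as a cobordism relative to the boundary from $DF\setminus B''$ to a ball. Extending it trivially gives a cobordism from $DF\#\RR^m$ to $\RR^m$. Both this cobordism and $H$ are built from handles of index less than $n$.

\subsection*{Step 2}
We put a metric on $V$. Fix a metric on $\RR^m\#\RR^m$ which is flat outside the neck. Scale it up by a large factor, to be specified in Step 5; the factor depends only on this metric. Choose a cube metric $h''$ whose flat box has room for the neck. Put $P''=Q\times[-1,0]$, with the metric $dt^2+e^{2t}h''$.

Resolve both $P''$ and $dt^2+e^{2t}h_+$ on $-\tau_*<t\leq0$, using
\[
\lambda=e^{\Theta(\tau)}/b,\qquad\tau=t,\qquad\Theta=4\log(\tau+\tau_*).
\]
We fix $\tau_*$ so small that Lemma \ref{resolve} applies. After doubling, we regard the two results as collars of $F''$ and $F'$ respectively.

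Near $G$ both metrics have the form $E^2d\tau^2+f^2(dx^2+h_G)$, with the same functions $E(\tau)$ and $f(\tau)$. Join them by the {\em bridge}
\begin{equation}\label{bridge}
E^2d\tau^2+a^2dx^2+f^2h_G,\qquad a=(1-\zeta(x))f+\zeta(x)e^t,\quad0\leq x\leq1,
\end{equation}
where $\zeta$ vanishes near $0$ and $1$, and equals $1$ on a middle interval. Both $a$ and $f$ are increasing and strictly convex functions of arc length, so the bridge is negative.

In the flat boxes $z$ depends only on $t$, and the metric is a small perturbation of a hyperbolic one. We cut off the term $e^{2v}dz^2$ around $B''$ and attach there the neck and a copy of $\RR^m$, both scaled by $e^t$.

The slice $t=0$ is now $DF\#\RR^m$, with a nonpositive metric away from the neck. It has $A>1/2$. Indeed, the ambient Hessian of $t$ restricts to the slice metric, the graph term in \eqref{gauss} is nonnegative, and $|dt|$ is close to $1$. On the modified parts $A$ is the same as for hyperbolic fibres, and on the bridge the claim is clear.

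By Lemma \ref{glue} we continue this slice by $dt^2+e^{2Kt}g_0$, with $K$ large. Up to scaling this is conformally compact. We attach the handles of $V$ by Lemma \ref{handle}, and make the new boundary $\RR^m$ flat by Lemma \ref{infty}.

The outcome is a fixed 2-negative block containing $V$. Outside a bounded part of $\RR^m$, and above some time $t_1$, its metric is $dt^2+\beta(t)^2|dx|^2$. Here $\beta',\beta''>0$, and $\beta=e^t$ until just before $t=0$. The block uses only the range $\tau\geq-\tau_*/2$ of the resolved collars.

\subsection*{Step 3}
We construct a long cube $P'=Q\times[-1,T]$. On $[-1,t_1+1]$ use $dt^2+\beta^2h'$. Here $h'$ is a cube metric whose slabs are long enough for the flat box to contain the block, and whose scale is very small.

Apply Lemma \ref{kasner} to each of the $m$ slabs, with $p<1/m$. This multiplies the scale by $\kappa^m$, and the slab lengths by $\kappa^m/L$ up to an error proportional to the new scale. Choose first $L$ large and then the scale of $h'$ small. Then an increasing path of cube metrics leads to $h_-/4$. We may therefore attach the metric of Lemma \ref{turn}, scaled by a factor $S$. By Lemma \ref{mono}, $S$ can be as large as we wish. Take $\sigma=1/S$.

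Now $P'$ has the form \eqref{form}, satisfies (ii) of Lemma \ref{turn}, and ends with $dt^2+e^{2t}h_+$ after a shift of time. On the earlier part the slices are strictly convex. So the function $\tau$ of Lemma \ref{turn} extends to $P'$. Reparametrize it to equal the shifted time on the final piece, and $t+\text{const}$ near $t=-1$. On $P''$ let $\tau$ be a function of $t$ with positive derivative, equal to $t$ on $[-1/2,0]$ and to the same $t+\text{const}$ near $t=-1$.

\subsection*{Step 4}
We feed the end of $P'$ back into the block. Keep $\Theta$ unchanged for $\tau\geq-\tau_*/2$. Extend it backwards so that $1/\Theta'$ is a convex smoothing of $\max\{(\tau+\tau_*)/4,\ 1/\Lambda\}$. Then $\Theta''\geq-\Theta'^2/4$. For $\tau\leq-\tau_*$ we have $\Theta'=\Lambda$ and $e^\Theta\leq C\Lambda^{-4}$.

Since $\nabla^2\tau>0$ on $\ker d\tau$, the function $\lambda=e^{\Theta(\tau)}/b$ satisfies \eqref{steep} with $c\,\Theta'$ in place of $\Lambda$. So for large $\Lambda$, Lemma \ref{resolve} resolves all of $P'$ and $P''$, and the block of Step 2 is not affected. Doubling gives 2-negative metrics on $F'\times[-1,T]$ and $F''\times[-1,0]$.

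Near $G$ the two sides now have different functions $E,f$ of $\tau$. They agree near the first slice and for $\tau\geq-\tau_*$. Uniformly in $\Lambda$, $\log E$ is bounded in $C^1$ and $\log f-\Theta$ is bounded in $C^2$. Extend the bridge \eqref{bridge} over the whole range of $\tau$, with $t$ the time of $P''$, interpolating $\log E$ and $\log f$ in $x$ inside $\{\zeta=1\}$.

The Gauss curvature of its two-dimensional base is at most $C$, and $\partial_\tau a/a\geq c$. For $\tau\leq-\tau_*$ it follows that $\nabla^2f/f\geq c\Lambda$ and $|d\log f|\geq c\Lambda$. Since $h_G$ is nonpositive, \eqref{warp} shows that the bridge is 2-negative there for large $\Lambda$. For $\tau\geq-\tau_*$ it is negative, as in Step 2.

In the cube containing $B'$, cut off $e^{2v}dz^2$ around the place reserved for the block. This is harmless, since the metric is negative there and $\dot z,\ddot z\to0$ as $\Lambda\to\infty$. Remove $B'\times[-1,t_1]$ and $B''\times[-1,0]$, insert the neck for $t\leq0$, and insert the block. Its lower end is glued to the last slices of $F'$, of the bridge and of $F''$. We now fix $\Lambda$.

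Before the block is inserted, this manifold is $\widehat F\times I$ with the plug $B'\times[t_1,T]$ attached as an $m$-handle along the neck. That is $\Omega$. We have thus obtained a 2-negative metric on $\Omega\cup V$.

\subsection*{Step 5}
We fill in $H$. As in Step 2, the first slice $\widehat F$ has $A>1/2$. Let $h_0$ be one quarter of its metric. We claim that
\begin{equation}\label{claim}
R^2h_0\prec h_0\qquad\text{for every }R\geq1.
\end{equation}

Away from the neck, $h_0$ is nonpositive by Lemma \ref{pieces}. Choose central parts of the slabs whose intersections contain the neck. Removing them and cutting along the mirrors leaves copies of one chamber $Y$. It consists of two resolved copies of $\mathcal K$ joined by a bridge, so it is simply connected and nonpositive. Let $h(\lambda,K)$ be obtained from $h_0$ by multiplying lengths by $K$ across the central slabs and on the neck, and by $\lambda$ in all other directions.

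First we show that, for all $\lambda>0$ and $K\geq1$,
\begin{equation}\label{round}
h(\lambda,K)\prec h(C_0\lambda,K/2).
\end{equation}
Apply Lemma \ref{kasner} to each of the $m$ central slab directions, with one common cut-off near the neck. Then cover the region where this cut-off is less than $1$ by finitely many sets with orthonormal coframes. On each set apply the lemma to the $m$ forms of the coframe, with a common cut-off equal to $1$ on that set. Near the neck each group of $m$ steps is a conformal change.

The total number $N$ of steps is fixed. Choose $p$ and $L$ with $\kappa^N/L<1/4$. The central and neck directions are then shortened by a factor of at least $4$, and the others are stretched by at most $\kappa^N$. An increasing path leads to $h(2\kappa^N\lambda,K/2)$. Near the neck only a fixed compact family of configurations occurs, up to scaling. So all these steps are valid once the neck is large enough. This is the factor chosen in Step 2, and \eqref{round} follows.

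Next let $\lambda$ be small and apply Lemma \ref{collar} to $Y$ with $\eta<\lambda^2$. Extend its paths over the central slabs as products, letting their lengths and the neck grow by a bounded factor. Starting from $R^2h_0$, we turn $Y$ into $\lambda^2Y_w$ with $w\leq CR^2/\lambda^2$. Lemma \ref{kasner}, applied with a new $p$ to the collars of each colour, brings $w$ below $1$. It stretches everything else by a factor $\kappa_1\leq C_p(R/\lambda)^{Cp}$. Lengthening the collars to $1$ and using the second path of Lemma \ref{collar}(iii), we get
\[
R^2h_0\prec h(\lambda_1,K_1),\qquad\lambda_1\leq C\kappa_1\lambda,\quad1\leq K_1\leq C\kappa_1R.
\]
Now apply \eqref{round} until $K\in[1/2,1)$. The first parameter becomes at most $C_0\lambda_1K_1^{\log_2C_0}$. If $p$ is small, this tends to zero with $\lambda$. A last increasing path leads to $h(1,1)=h_0$, and \eqref{claim} is proved.

Starting from $\HH^n$, Lemmas \ref{handle} and \ref{infty} give a 2-negative metric on the interior of $H$. It contains a hyperbolic ball of any prescribed radius and ends with $\rho^{-2}(d\rho^2+h_0)$. Cut it at a small $\rho$. By \eqref{claim} with $R=2/\rho$ and Lemma \ref{glue}, it can be joined to a scaled copy of $\Omega\cup V$. This proves $(T_n)$.

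\subsection*{Step 6}
A connected open $n$-manifold is an increasing union of compact domains, each obtained from the previous one by adding a collar and handles of index less than $n$. Apply Lemma \ref{handle} repeatedly, starting from $\HH^n$. At stage $i$, leave unchanged a compact core which contains the previous core and the ball of radius $i$ about a base point. The limit is a complete 2-negative metric on the manifold. This completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{aub} T. Aubin, {\em M\'etriques riemanniennes et courbure}, J. Differential Geom. 4 (1970), 383--424.

\bibitem{bw} C. B\"ohm and B. Wilking, {\em Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008), 1079--1097.

\bibitem{bro} R. Brooks, {\em A construction of metrics of negative Ricci curvature}, J. Differential Geom. 29 (1989), 85--94.

\bibitem{cat} G. Catino, {\em Metrics of constant negative scalar-Weyl curvature}, arXiv:2101.07572.

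\bibitem{dav} M. W. Davis, {\em The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{fj} F. T. Farrell and L. E. Jones, {\em Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. 2 (1989), 899--908.

\bibitem{gy} L. Z. Gao and S.-T. Yau, {\em The existence of negatively Ricci curved metrics on three manifolds}, Invent. Math. 85 (1986), 637--652.

\bibitem{loh} J. Lohkamp, {\em Metrics of negative Ricci curvature}, Ann. of Math. 140 (1994), 655--683.

\bibitem{mm} M. J. Micallef and J. D. Moore, {\em Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988), 199--227.

\bibitem{mou} G. Moussong, {\em Hyperbolic Coxeter groups}, Ph.D. thesis, Ohio State University, 1988.

\bibitem{ont} P. Ontaneda, {\em Riemannian hyperbolization}, Publ. Math. IH\'ES 131 (2020), 1--72.

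\bibitem{per} G. Perelman, {\em Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison geometry, MSRI Publ. 30, 1997, 157--163.

\bibitem{rw} P. Reiser and D. J. Wraith, {\em A generalization of the Perelman gluing theorem and applications}, arXiv:2308.06996.

\bibitem{ses} H. Seshadri, {\em A note on negative isotropic curvature}, arXiv:math/0311344.

\bibitem{wz} W. Wang and J. Zhu, {\em The metric extension problem under positive and negative curvature conditions}, arXiv:2609.21518.

\end{thebibliography}

\end{document}
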